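\documentclass[11pt,letterpaper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[sort,nocompress]{cite}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\BWT}{\mathit{BWT}}
\newcommand{\SA}{\mathit{SA}}
\newcommand{\LF}{\mathit{LF}}
\newcommand{\polylog}{\mathop{\mathrm{polylog}}}

\begin{document}

\title{Decoding Macro Schemes and the Run-Length BWT\\ in Compressed Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
A \emph{substring equation} states that two intervals of an unknown string of length $n$ have the same content. Such equations underlie all dictionary compressors, and their endpoints induce string attractors. We show that any system of $k$ substring equations can be solved deterministically in $\bigO(k\log^5 n)$ time, the solution being returned as a grammar and as a random-access structure. To our knowledge, all earlier algorithms need either $\Omega(n)$ time or time at least quadratic in $k$.
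We apply the result to the two compressed formats that had no near-linear decoder. A macro scheme with $b$ directives is converted to a grammar in $\bigO(b\log^5 n)$ time, whatever its height. A Burrows-Wheeler transform with $r$ runs is converted to a grammar, and supplied with the suffix array samples of the $r$-index, in $\bigO(r\log^5 n)$ time. Combined with known conversions, this makes macro schemes, grammars, LZ77 and the run-length BWT all equivalent under conversions that take time linear in the compressed size, up to factors polylogarithmic in $n$.
Finally, we extend the algorithm to equations that reverse their intervals. This solves the orbit counting problem of Agol, Hass and Thurston, and hence counts the components of a normal curve or surface, within the same time bound.
\end{abstract}

\section{Introduction}

Repetitive collections, such as sets of genomes or versioned documents, are often far too long to be processed in plain form. They are stored with dictionary compressors, and the choice of the compressor depends on the task. Grammars, or \emph{straight-line programs} (SLPs), are convenient for computation. The Lempel-Ziv factorization (LZ77), of size $z$, is small and easy to build. The run-length Burrows-Wheeler transform (RLBWT), of size $r$, is the basis of the $r$-index~\cite{GNP}. \emph{Macro schemes}~\cite{SS} may copy text from either direction, and their size $b$ can be asymptotically smaller than $z$~\cite{NOP}. Still more freedom is offered by undirected systems of substring equations, which were recently used to store a string within the size of its smallest suffixient set~\cite{SB}.

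Prezza~\cite{Prezza} and Kempa and Prezza~\cite{KP} explained what these formats have in common: each induces a small \emph{string attractor}, a set of positions touched by some occurrence of every substring. From an attractor one obtains a grammar, and a random-access structure called the A-DAG, that are only a polylogarithmic factor larger. These reductions compare \emph{sizes}. To carry them out one must find the occurrences that touch the attractor, and the attractor does not say where they are.

Much less is known about \emph{time}. An algorithm runs in \emph{compressed time} if it takes $\bigO(k\polylog n)$ time on a representation of size $k$ of a string of length $n$. Rytter~\cite{Rytter} converts LZ77 to a grammar in compressed time, the opposite conversion follows from~\cite{NIIBT}, and Kempa and Kociumaka convert LZ77 to the RLBWT~\cite{KK20} and to a compressed suffix array~\cite{KK23}. All of these start from a format in which each piece is defined by earlier pieces. Macro schemes and the RLBWT come with no such order: a letter may be reached only after $\Theta(n)$ jumps back and forth. The dedicated conversions from the RLBWT take $\Omega(n)$ time~\cite{PP,NT}, and general substring equations can be solved in $\bigO(n+k)$ time~\cite{GKRRW}. Algorithms polynomial in $k$ and $\log n$ are known from the study of word equations~\cite{PR} and from topology~\cite{AHT,EN}, but we know of none whose bound is subquadratic in $k$. For interval exchanges, the special case that contains the RLBWT, the bound of Erickson and Nayyeri~\cite{EN} is $\bigO(k^2\log n)$.

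Is the equivalence of dictionary compressors, then, also an algorithmic one? We prove that it is. Our main result, Theorem~\ref{th:main}, solves an arbitrary system of $k$ substring equations in deterministic $\bigO(k\log^5 n)$ time. It builds an A-DAG around the endpoints of the equations, from the top level down, before a single letter of the solution is known.

We then use the theorem to decode compressed formats. One application decodes a macro scheme, and two applications decode the RLBWT. As a result, LZ77 and the RLBWT can be computed in compressed time from any of the formats above. In the last technical section we allow equations to reverse their intervals. This gives an $\bigO(k\log^5 n)$-time algorithm for the orbit counting problem, which is the main tool of Agol, Hass and Thurston~\cite{AHT} for handling normal surfaces.

Several ingredients come from earlier work. Processing equations from long to short, and dropping the redundant ones at each length, is the strategy of Gawrychowski et al.~\cite{GKRRW}, who apply it to all $n$ positions. The layout of the levels is that of the A-DAG~\cite{Prezza}. Merging periods by greatest common divisors is a step of~\cite{AHT}, and we sparsify graphs by Awerbuch's ball growing~\cite{Awerbuch}. The obstacle to combining them is that we can afford only about $k\log k$ blocks per level, and equations do not map blocks to blocks. Each jump causes a rounding error, and the errors add up along a chain. We overcome this with a search that follows exact positions and rounds only $\bigO(\log k)$ times, and with certificates that let it leave a periodic region in one step.

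The proofs of Lemmas~\ref{lem:route} and~\ref{lem:sparse} are given in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

We use a word RAM with words of $\Theta(\log n)$ bits. Logarithms are in base two. An SLP is a grammar with rules $X\rightarrow YZ$ that generates exactly one string. A \emph{macro scheme} for $S[1..n]$ is a set of directives $S[i..j]\leftarrow S[i'..j']$ and $S[i]\leftarrow c$, with $c$ a letter, such that from each position some chain of copies leads to an explicit letter. LZ77 is a special case. We use two classical results.

\begin{lemma}[Fine and Wilf~\cite{FW}]\label{lem:fw}
A string of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.
\end{lemma}

\begin{lemma}[Rytter~\cite{Rytter}]\label{lem:rytter}
Let a string of length $N$ be given as $m$ phrases, each a letter or a copy of a substring of the concatenation of the preceding phrases. In $\bigO(m\log N)$ time one can build an SLP of size $\bigO(m\log N)$ and height $\bigO(\log N)$ for the string, or for any given substring of it.
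\end{lemma}

\section{Solving substring equations}\label{sec:solve}

\begin{definition}\label{def:system}
An \emph{equation} is a triple $(x,y,\ell)$ such that the intervals $[x,x+\ell-1]$ and $[y,y+\ell-1]$ lie in $[1,n]$. Its \emph{elementary pairs} are $(x+d,y+d)$ for $0\le d<\ell$. The \emph{classes} of a system of equations are those of the equivalence relation generated by all elementary pairs. The \emph{endpoints} of the system are $1$, $n$, and the first and last positions of all its intervals.
\end{definition}

A string satisfies the system exactly when it is constant on each class. We consider at most $k$ equations, with $2\le k\le n^{\bigO(1)}$, together with a set $\Gamma$ of $\bigO(k)$ positions that contains all endpoints. A class is \emph{marked} if it meets $\Gamma$. The \emph{class string} $T$ is defined as follows: $T[x]$ is the smallest element of $\Gamma$ in the class of $x$, or $\bot$ if that class is unmarked.

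\begin{example}
Let $n=6$, with equations $(1,4,3)$ and $(1,6,1)$. The classes are $\{1,3,4,6\}$ and $\{2,5\}$, so the most general solution is \texttt{abaaba}. For $\Gamma=\{1,3,4,6\}$ we have $T=1\,\bot\,1\,1\,\bot\,1$.
\end{example}

For a macro scheme, the endpoints and the explicit positions form the attractor of~\cite{Prezza}, and every class is marked. In general there can be many unmarked classes. Section~\ref{sec:pairings} shows that they can be read off from $T$ as well.

\begin{theorem}\label{th:main}
Given the equations and $\Gamma$, one can compute deterministically
\begin{enumerate}
\item a structure of $\bigO(k\log k\log n)$ words that returns any $T[x]$ in $\bigO(\log n)$ time, and
\item an SLP for $T$ of size $\bigO(k\log k\log^2 n)$ and height $\bigO(\log n)$.
\end{enumerate}
The running time is $\bigO\big(k\log k\log n\,(\log n+\log^3k)\big)\subseteq\bigO(k\log^5 n)$.
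\end{theorem}

For the proof, we regard each integer outside $[1,n]$ as an unmarked class of its own. Let $G[x]$ denote the class of the integer $x$, so that $G$ is the most general solution. The algorithm never evaluates $G$. We write $N(a)$ for the set of integers at distance at most $a$ from $\Gamma$.

\subsection{Links}

The algorithm manipulates equalities between substrings of $G$. Each of them carries a record of an occurrence that starts in $\Gamma$.

\begin{definition}\label{def:link}
A \emph{link of radius $w$} is a pair $(x,y)$ of integers that either has $x=y$, or is stored with a \emph{certificate} $(\beta,s)$ such that $\beta\in\Gamma$, $s\ge w$, and
\[
G[x-s..x+w]=G[y-s..y+w]=G[\beta..\beta+s+w].
\]
\end{definition}

\begin{example}\label{ex:link}
For an equation $(x,y,\ell)$ and $w\le d\le\ell-1-w$, the elementary pair $(x+d,y+d)$ is a link of radius $w$, with certificate $(x,d)$. We call such an elementary pair \emph{$w$-deep}. Both positions of an elementary pair that is not $w$-deep lie in $N(w)$.
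\end{example}

A link can be reversed, and its radius can be decreased. We use four more operations.

\begin{lemma}\label{lem:links}
From links of radius $w$ we can compute the following.
\begin{enumerate}
\item From $(x,y)$ and $|d|\le w$, the link $(x+d,y+d)$ of radius $w-|d|$.
\item From $(x,y)$ and $(y,y')$, the link $(x,y')$ of radius $w$.
\item From $(x,y)$ with $0<|x-y|\le w$, a link $(x,t)$ of radius $w$ with $t\in N(w+|x-y|)$.
\item From $(x,x+p_1),\dots,(x,x+p_m)$ with $0<|p_j|\le w$, the link $(x,x+g)$ of radius $w-g$, where $g=\gcd(p_1,\dots,p_m)$.
\end{enumerate}
The first three take constant time and the last takes $\bigO(m+\log w)$ time.
\end{lemma}
\begin{proof}
For (1), replace $(\beta,s)$ by $(\beta,s+d)$. For (2), keep the certificate with the smaller $s$. Links with equal ends need no work.

For (3), let $p=|x-y|$. The string $G[x-s..x+w]$ has period $p$. Take $s'\equiv s\pmod p$ with $w\le s'<w+p$, so that $s'\le s$. The suffix $G[x-s'..x+w]$ starts at an offset divisible by $p$, and so is also a prefix of that string. It therefore equals $G[\beta..\beta+s'+w]$. Take $t=\beta+s'$ with certificate $(\beta,s')$.

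For (4), let $(\beta,s)$ be the certificate with the smallest $s$. The string $G[x-s..x+w]$ has length more than $2w$ and has every period $|p_j|$. By Lemma~\ref{lem:fw} it has period $g$, so $(\beta,s)$ certifies $(x,x+g)$ with radius $w-g$. Keeping a running gcd takes $\bigO(m+\log w)$ steps of Euclid's algorithm in total. \qed
\end{proof}

Let $E$ be a set of links of radius at least $a$. The graph $(E,a)$ has the integers as vertices, and an edge between $x+d$ and $y+d$ for every $(x,y)\in E$ and $|d|\le a$. Positions connected in $(E,a)$ belong to the same class. In our sets of links the radius will be several times larger than $a$, and this slack absorbs the rounding errors.

\subsection{Routing and sparsification}

Fix an integer $\lambda=\Theta(\log k)$ with $2^{\lambda-2}>ck\lambda^2$. Here $c$ is a sufficiently large absolute constant, and the constants hidden in our counts of links and cells do not depend on it. At \emph{scale} $L$, a power of two, we put
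\[
\Lambda=\lambda L,\qquad \rho=24\Lambda,
\]
and we call the intervals $[jL,(j+1)L-1]$, for $j\in\mathbb Z$, \emph{cells}. Only $\bigO(k\lambda)$ cells meet $N(5\rho)$.

The first lemma moves each of these cells close to $\Gamma$, or proves that it can be ignored.

\begin{lemma}[Routing]\label{lem:route}
Let $E$ be a set of $\bigO(k\lambda)$ links of radius $\rho$. In $\bigO(k\lambda^4)$ time we can give each cell $C$ that meets $N(5\rho)$ one of two answers.
\begin{enumerate}
\item $C$ is \emph{free}: none of its positions is connected in $(E,4\Lambda)$ to a position of $N(\rho)$.
\item $C$ has a \emph{shift} $\tau_C$: for every $x\in C$ we have $x+\tau_C\in N(2\rho)$, and $(x,x+\tau_C)$ is a link of radius $18\Lambda$ whose certificate is available in constant time.
\end{enumerate}
\end{lemma}

Moving the cells breaks the links into pieces. The second lemma prevents the number of pieces from growing from one scale to the next.

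\begin{lemma}[Sparsification]\label{lem:sparse}
Let $F$ be a set of $\bigO(k\lambda^2)$ links of radius $18\Lambda$ whose ends lie in $M=\bigO(k\lambda)$ cells. In $\bigO(k\lambda^3+k\lambda\log n)$ time we can compute a set $E'$ of at most $2M$ links of radius $12\Lambda$, with ends within distance $2\Lambda$ of those cells, such that positions connected in $(F,L)$ are also connected in $(E',2\Lambda)$.
\end{lemma}

\subsection{Building the A-DAG}

We now prove Theorem~\ref{th:main}. Write $x\sim_w y$ if $x$ and $y$ are connected by a chain, possibly empty, of $w$-deep elementary pairs. The \emph{zone} $D_L$ is the union of the cells of scale $2L$ that meet $N(4\rho)$. Thus $D_L$ consists of $\bigO(k\lambda)$ cells of scale $L$, and $D_{L/2}$ is the union of the cells of scale $L$ that meet $N(2\rho)$. In particular,
\[
N(2\rho)\subseteq D_{L/2}\subseteq N(4\rho)\subseteq D_L .
\]
We go through the scales in decreasing order. On reaching scale $L$ we hold a set $E$ of links with the following invariant.
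\begin{itemize}
\item[(a)] $E$ has $\bigO(k\lambda)$ links of radius $\rho$, and their ends are within distance $4\Lambda$ of $D_L$.
\item[(b)] If $x,y\in D_L$ belong to a marked class and $x\sim_\rho y$, then they are connected in $(E,4\Lambda)$.
\end{itemize}
The first scale $L_0$ is the smallest power of two that is at least $n$. At this scale no pair is $\rho$-deep, so $E=\emptyset$ satisfies the invariant. Moreover $[1,n]\subseteq D_{L_0}$.

\begin{lemma}\label{lem:reach}
Under the invariant, each $x\in D_L$ in a marked class is connected in $(E,4\Lambda)$ to a position of $N(\rho)$.
\end{lemma}
\begin{proof}
Follow a chain of elementary pairs from $x$ to $\Gamma$, and stop at its first position $y\in N(\rho)$. Every pair used contains a position outside $N(\rho)$, so it is $\rho$-deep. Hence $x\sim_\rho y$, and (b) applies. \qed
\end{proof}

For $L\ge2$, we pass to scale $L/2$ in four steps.

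\paragraph{Step 1: route.} Apply Lemma~\ref{lem:route} to $E$. Define a partial map $\varphi$ on the cells that meet $N(5\rho)$. On the cells of $D_{L/2}$ it is the identity. On any other cell $C$ it is $x\mapsto x+\tau_C$ if $C$ has a shift, and is undefined if $C$ is free. The map $\varphi$ preserves classes and takes values in $D_{L/2}$. Its restriction to $D_L$ is stored as one level of the data structure.

\paragraph{Step 2: move the links.} By (a), all edges of $(E,4\Lambda)$ lie in $N(5\rho)$. For each $(x,y)\in E$, cut the range $|d|\le4\Lambda$ into $\bigO(\lambda)$ intervals on which neither $x+d$ nor $y+d$ changes cell. For each interval, with first element $d$, put the pair
\[
\big(\varphi(x+d),\ \varphi(y+d)\big)
\]
into a set $F$, provided both values are defined. By Lemma~\ref{lem:links}(1,2) this pair is a link of radius $18\Lambda$. The intervals have length at most $L$. So $\varphi$ sends each edge of $(E,4\Lambda)$ on which it is defined to an edge of $(F,L)$.

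\paragraph{Step 3: sparsify.} The ends of the links of $F$ lie in $D_{L/2}$. Apply Lemma~\ref{lem:sparse} to obtain $E'$.

\paragraph{Step 4: add the pairs that become deep.} In each input equation, the elementary pairs that are $\rho/2$-deep but not $\rho$-deep form at most two intervals, of total length at most $\rho$. Choose $\bigO(1)$ of these pairs so that each of the others is within offset $2\Lambda$ of a chosen one. By Example~\ref{ex:link}, the chosen pairs are links of radius $\rho/2=12\Lambda$ with ends in $N(\rho)$. Add them to $E'$.

\begin{lemma}\label{lem:invariant}
The set $E'$ satisfies the invariant at scale $L/2$. Moreover, $\varphi$ is defined on every position of $D_L$ that belongs to a marked class.
\end{lemma}
\begin{proof}
The last claim follows from Lemma~\ref{lem:reach}, since such a position cannot be in a free cell. At scale $L/2$ the quantities $\rho$ and $4\Lambda$ become $12\Lambda$ and $2\Lambda$, so (a) holds by construction.

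For (b), let $x,y\in D_{L/2}$ be in a marked class, and suppose first that $x\sim_\rho y$. They are joined by a path in $(E,4\Lambda)$. By Lemma~\ref{lem:reach}, every position on this path is connected to $N(\rho)$, so $\varphi$ is defined on the whole path. Its image is a path in $(F,L)$ from $\varphi(x)=x$ to $\varphi(y)=y$. By Lemma~\ref{lem:sparse}, $x$ and $y$ are connected in $(E',2\Lambda)$.

Now suppose only that $x\sim_{\rho/2}y$. Cut a witnessing chain at the pairs that are not $\rho$-deep. These pairs lie in $N(\rho)\subseteq D_{L/2}$, and Step~4 made them edges of $(E',2\Lambda)$. The remaining pieces are chains of $\rho$-deep pairs between positions of $D_{L/2}$, and they are covered by the first case. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:main}]
Perform the four steps for $L=L_0,L_0/2,\dots,2$. At scale $1$, write down the $\bigO(k\lambda^2)$ edges of $(E,4\lambda)$ and the $\bigO(k\lambda)$ elementary pairs that are not $\rho$-deep, and compute the connected components of this graph. Connected positions are in the same class. Conversely, two positions of $D_1$ in the same marked class are connected: cut a chain between them at the pairs that are not $\rho$-deep, and apply (b) to the pieces. Since $\Gamma\subseteq D_1$, we obtain $T[x]$ for all $x\in D_1$.

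Let $W_L$ be the string obtained by reading $T$ on $D_L$ from left to right. We know $W_1$, which has length $\bigO(k\lambda)$. For $L\ge2$, the string $W_L$ consists of $\bigO(k\lambda)$ blocks of length $L$, one per cell. If $\varphi$ is defined on the cell, the block is a substring of $W_{L/2}$, and we store its offset there. Otherwise the block is $\bot^L$, by Lemma~\ref{lem:invariant}. The string $T[1..n]$ is a substring of $W_{L_0}$, so any letter is found by following at most one offset per level. This proves (1).

The same description parses the string $\bot^{L_0}W_1W_2W_4\cdots W_{L_0}$, of length $n^{\bigO(1)}$, into $\bigO(k\lambda\log n)$ phrases that copy from the left. Lemma~\ref{lem:rytter} gives (2) in $\bigO(k\lambda\log^2n)$ time. Each of the $\bigO(\log n)$ scales costs $\bigO(k\lambda^4+k\lambda\log n)$ time, which gives the stated bound. \qed
\end{proof}

\section{Applications: conversions between compressed formats}\label{sec:apps}

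Table~\ref{tab:times} compares our bounds with the earlier ones known to us. We start with the formats that are already systems of equations.

\begin{table}
\begin{center}
\begin{tabular}{l|l|l}
Task & Earlier bounds & This paper\\
\hline
Solving $k$ substring equations & $\bigO(n+k)$~\cite{GKRRW}, \ $\mathrm{poly}(k,\log n)$~\cite{PR} & $\bigO(k\log^5n)$\\
Macro scheme to SLP & as above, with $k=b$ & $\bigO(b\log^5n)$\\
\hline
RLBWT to SLP & $\Omega(n)$ by inversion, quadratic in $r$ via~\cite{EN}~ & $\bigO(r\log^5n)$\\
RLBWT to LZ77 & $\Omega(n)$ in~\cite{PP,NT} & $\bigO(r\polylog n)$\\
\hline
Orbits of $k$ interval pairings~ & $\mathrm{poly}(k,\log n)$~\cite{AHT} & $\bigO(k\log^5n)$\\
\end{tabular}
\end{center}
\caption{Running times in word operations.}\label{tab:times}
\end{table}

\begin{theorem}\label{th:macro}
Given $k$ constraints on $S[1..n]$, each a substring equation or an assignment $S[i]=c$, we can decide in $\bigO(k\log^5n)$ time whether they are consistent and whether they determine every letter. If so, we obtain an SLP for $S$ and a structure of $\bigO(k\log k\log n)$ words with $\bigO(\log n)$-time access to $S$. In particular, this holds for every macro scheme with $k$ directives.
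\end{theorem}
\begin{proof}
Add the assigned positions to $\Gamma$ and apply Theorem~\ref{th:main}. With $\bigO(k)$ accesses to $T$, we find the letters assigned to each marked class. The constraints are consistent if and only if no class receives two different letters. They determine every letter if and only if each marked class receives one and $\bot$ does not occur in $T$. In that case $S$ is obtained from $T$ by renaming letters. In a macro scheme every position is connected to an explicit letter, so the scheme determines its string. \qed
\end{proof}

The RLBWT is not directly of this form. It does induce a macro scheme of size $2r$~\cite{NOP}, but writing this scheme down requires suffix array values that the RLBWT does not store. We recover them by solving a first system of equations, on the rows of the transform.

Let $S[1..n]$ end with a unique smallest letter $\$$. Let $\SA$ be its suffix array, and let $\BWT[i]=S[\SA[i]-1]$, where $S[0]$ stands for $S[n]$. The permutation $\LF$ is defined by $\SA[\LF(i)]\equiv\SA[i]-1\pmod n$, and it has a single cycle. It is a translation on each run of $\BWT$, and these $r$ translations are found by stably sorting the runs by letter.

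\begin{theorem}\label{th:bwt}
Given the RLBWT of $S$, with $r$ runs, we can compute in $\bigO(r\log^5n)$ time the values of $\SA$ at the first and last row of every run, and an SLP for $S$.
\end{theorem}
\begin{proof}
Let $Q$ be the set of the first and last rows of the runs. For each run $[s,e]$ with $e-s\ge2$, take the equation $(s+1,\LF(s+1),e-s-1)$. The elementary pairs are exactly the pairs $(i,\LF(i))$ with $i\notin Q$. So the classes are the arcs obtained by cutting the cycle of $\LF$ after each element of $Q$. Add $Q$ to $\Gamma$ and apply Theorem~\ref{th:main}.

Each arc contains exactly one $q\in Q$, as its last row. Its length $\nu(q)$ is the number of occurrences of the letter $T[q]$ in $T$, and one top-down pass over the SLP counts all letters. For $q'\in Q$, the letter $T[\LF(q')]$ identifies the next element $q$ of $Q$ along the cycle, and
\[
\SA[q]\equiv\SA[q']-\nu(q)\pmod n .
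\]
The row with $\BWT[q']=\$$ is in $Q$ and has $\SA[q']=1$. Going once around the cycle from this row gives $\SA$ on all of $Q$.

We now build the macro scheme, as in~\cite{NOP}. Let $P$ be the set of the values of $\SA$ at the first rows of the runs. It contains $1$ and $n$. For $p=\SA[i]$ with $i>1$, let $\Phi(p)=\SA[i-1]$. If $p\notin P$, then rows $i-1$ and $i$ are in the same run, so
\[
\Phi(p-1)=\Phi(p)-1\qquad\text{and}\qquad S[p-1]=S[\Phi(p-1)] .
\]
For consecutive elements $p<p'$ of $P$, this justifies the (possibly empty) directive
\[
S[p..p'-2]\leftarrow S[\Phi(p)..\Phi(p)+p'-p-2].
\]
Here $\Phi(p)$ is known, being the value of $\SA$ at the last row of a run. The letter $S[p'-1]$ is the letter of the run that starts at the row of $p'$, and $S[n]=\$$. Each position is copied from the start of a lexicographically smaller suffix, so these at most $2r$ directives form a macro scheme. Apply Theorem~\ref{th:macro}. \qed
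\end{proof}

The values computed in the first half of the proof are the samples used by the $r$-index~\cite{GNP}. They also give the attractor that~\cite{Prezza} associates with the RLBWT.

For the opposite direction we use two known results. An SLP with $g$ rules can be converted to LZ77 in $\bigO(g\polylog n)$ time~\cite{NIIBT}. LZ77 can be converted to the RLBWT in $\bigO(z\polylog n)$ time by a Las Vegas algorithm~\cite{KK20}. Since $z$ is at most the size of any SLP for the string, we obtain:

\begin{corollary}\label{cor:all}
Let $S[1..n]$ be given, in size $k$, as an SLP, an LZ77 factorization, an RLBWT, a macro scheme, or a system of substring equations and assignments that determines it. An SLP, the LZ77 factorization and the RLBWT of $S$ can all be computed in $\bigO(k\polylog n)$ time. Only the conversion to the RLBWT is randomized.
\end{corollary}

Thus every problem that can be solved in compressed time on one of these formats can be solved in compressed time on all of them. For example, reversing an SLP is trivial, so the RLBWT of the reversed text can be computed from the RLBWT of the text in $\bigO(r\polylog n)$ time.

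\section{Generalizations to interval pairings}\label{sec:pairings}

We finish with systems that leave many classes unmarked, and whose equations may reverse their intervals.

\begin{definition}
A \emph{pairing} is an increasing or decreasing bijection between two intervals of $[1,n]$. The \emph{orbits} of a set of pairings are the classes of the equivalence relation that they generate.
\end{definition}

We first describe the unmarked classes of an ordinary system. For a set $C$ of positions, let $C+i=\{x+i:x\in C\}$.

\begin{lemma}\label{lem:strips}
Suppose that $\Gamma$ contains the endpoints and their neighbours in $[1,n]$. Then all positions of a marked class $C$ are followed in $T$ by the same number $m_C$ of letters $\bot$. The sets $C+i$, for $C$ marked and $1\le i\le m_C$, are exactly the unmarked classes in $[1,n]$, each listed once.
\end{lemma}
\begin{proof}
If an elementary pair contains a position that is not an endpoint, then shifting the pair by $\pm1$ gives an elementary pair. So if a class $C$ contains no endpoint, each of $C+1$ and $C-1$ lies within one class.

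Let $T[x]=\bot$, so that the class of $x$ contains no endpoint. Suppose that the class of $x-1$ contains one. Follow a chain from $x-1$ up to its first endpoint $u$. Shifting this chain by one connects $x$ to $u+1\in\Gamma$, a contradiction. So neither class contains an endpoint, and the shift by one is a bijection between them. Since $1$ and $n$ are marked, the lemma follows by applying this along each maximal run of $\bot$. \qed
\end{proof}

\begin{theorem}\label{th:orbits}
The orbits of $k$ pairings on $[1,n]$ can be counted in $\bigO(k\log^5n)$ time.
\end{theorem}
\begin{proof}
We work on $[1,2n]$, with the reflection $\iota(x)=2n+1-x$. Replace an increasing pairing $f$ by $f$ and $\iota f\iota$, and a decreasing one by $\iota f$ and $f\iota$. This gives $2k$ equations, whose classes are permuted by $\iota$. Identifying $x$ with $\iota(x)$ turns the sets $C\cup\iota(C)$ into the orbits. So the number of orbits is half the sum of the number of classes and the number of classes fixed by $\iota$.

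Let $\Gamma$ consist of the endpoints and their neighbours, a set closed under $\iota$, and apply Theorem~\ref{th:main}. With $\bigO(k)$ accesses we find the marked classes and the action of $\iota$ on them. For each marked class $C$, pick $\beta\in C\cap\Gamma$ and find $m_C$ by locating the first letter other than $\bot$ after $\beta$. This takes $\bigO(\log n)$ time on the SLP, once the nonterminals that expand only to $\bot$ are flagged. By Lemma~\ref{lem:strips}, there are $\sum_C(1+m_C)$ classes.

If $m_C>0$, let $C'$ be the class of $\iota(\beta+m_C+1)$. Then $\iota$ maps $C+i$ to $C'+(m_C+1-i)$. So the family of $C$ contains one fixed unmarked class if $C'=C$ and $m_C$ is odd, and none otherwise. \qed
\end{proof}

Consider a normal curve in a surface with $t$ triangles, or a normal surface in a 3-manifold with $t$ tetrahedra, that meets the edges of the triangulation in $n$ points. Its components are the orbits of $\bigO(t)$ pairings on these points~\cite{AHT}.

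\begin{corollary}
The components of such a normal curve or surface can be counted from its normal coordinates with $\bigO(t\log^5(n+t))$ word operations.
\end{corollary}

By the finer bound in Theorem~\ref{th:main}, for $n\ge t$ the count is $\bigO(t\log t\log n\,(\log n+\log^3t))$. For curves this improves on the $\bigO(t^2\log n)$ operations of~\cite{EN} whenever $\log n=o(t/\log t)$, but not for larger $n$.

\section{Conclusions}

We showed that substring equations can be solved in time nearly linear in their number and polylogarithmic in the length of the string. The equivalence of dictionary compressors established through string attractors therefore holds for running time as well as for size. The same algorithm counts the orbits of interval pairings.

Several questions remain. We have not optimized the logarithmic factors, and it would be interesting to reach $\bigO(k\log n)$ time for building the random-access structure. Our algorithm uses $\bigO(k\polylog n)$ words, and we do not know whether $\bigO(k)$ words of working space suffice to test a macro scheme for validity in compressed time. Finally, the algorithm needs all equations in advance. An incremental version, with polylogarithmic time per added equation, would be a union-find structure that merges whole intervals of an exponentially large universe.

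\begin{thebibliography}{99}

\bibitem{AHT} I.~Agol, J.~Hass, and W.~Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.}, 358(9):3821--3850, 2006.

\bibitem{Awerbuch} B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM}, 32(4):804--823, 1985.

\bibitem{EN} J.~Erickson and A.~Nayyeri. Tracing compressed curves in triangulated surfaces. \emph{Discrete Comput. Geom.}, 49(4):823--863, 2013.

\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.}, 16(1):109--114, 1965.

\bibitem{GNP} T.~Gagie, G.~Navarro, and N.~Prezza. Fully functional suffix trees and optimal text searching in BWT-runs bounded space. \emph{J. ACM}, 67(1), 2020.

\bibitem{GKRRW} P.~Gawrychowski, T.~Kociumaka, J.~Radoszewski, W.~Rytter, and T.~Wale\'n. Universal reconstruction of a string. \emph{Theoret. Comput. Sci.}, 812:174--186, 2020.

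\bibitem{KK20} D.~Kempa and T.~Kociumaka. Resolution of the Burrows-Wheeler transform conjecture. In \emph{Proc. FOCS}, 2020.

\bibitem{KK23} D.~Kempa and T.~Kociumaka. Collapsing the hierarchy of compressed data structures: suffix arrays in optimal compressed space. In \emph{Proc. FOCS}, 2023.

\bibitem{KP} D.~Kempa and N.~Prezza. At the roots of dictionary compression: string attractors. In \emph{Proc. STOC}, pages 827--840, 2018.

\bibitem{NOP} G.~Navarro, C.~Ochoa, and N.~Prezza. On the approximation ratio of ordered parsings. \emph{IEEE Trans. Inform. Theory}, 67(2):1008--1026, 2021.

\bibitem{NIIBT} T.~Nishimoto, T.~I, S.~Inenaga, H.~Bannai, and M.~Takeda. Dynamic index and LZ factorization in compressed space. \emph{Discrete Appl. Math.}, 274:116--129, 2020.

\bibitem{NT} T.~Nishimoto and Y.~Tabei. Conversion from RLBWT to LZ77. In \emph{Proc. CPM}, 2019.

\bibitem{PR} W.~Plandowski and W.~Rytter. Application of Lempel-Ziv encodings to the solution of word equations. In \emph{Proc. ICALP}, pages 731--742, 1998.

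\bibitem{PP} A.~Policriti and N.~Prezza. From LZ77 to the run-length encoded Burrows-Wheeler transform, and back. In \emph{Proc. CPM}, 2017.

\bibitem{Prezza} N.~Prezza. String attractors. arXiv:1709.05314, 2017.

\bibitem{Rytter} W.~Rytter. Application of Lempel-Ziv factorization to the approximation of grammar-based compression. \emph{Theoret. Comput. Sci.}, 302:211--222, 2003.

\bibitem{SB} H.~Shibata and H.~Bannai. String representation based on substring equation systems. arXiv:2604.04377, 2026.

\bibitem{SS} J.~A. Storer and T.~G. Szymanski. Data compression via textual substitution. \emph{J. ACM}, 29(4):928--951, 1982.

\end{thebibliography}

\appendix

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:route}}

We run phases $i=0,1,\dots,\lambda-2$. Phase $i$ searches the graph $H_i=(E,U_i)$, where
\[
U_i=4\Lambda+(i+1)L .
\]
Note that $U_{i+1}\le5\Lambda$ in every phase. By Lemma~\ref{lem:links}(1,2), a path in $H_i$ yields a link of radius $\rho-U_i$ between its ends. A path in $H_i$ that is shifted by at most $L$ becomes a path in $H_{i+1}$.

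For each cell that meets $N(5\rho)$, call its first position a \emph{seed}. At the start of phase $i$, every unanswered seed $s$ is attached to a position $v$, its \emph{centre}, and has an offset $d_s$ such that
\begin{itemize}
\item $|d_s|\le iL$,
\item $s+d_s$ is connected to $v$ in $H_i$, and
\item we hold the link $(s+d_s,v)$ with radius $\rho-U_i$.
\end{itemize}
Initially each seed is its own centre, with offset $0$.

\paragraph{One phase.} We process the centres one at a time. From a centre $v$ we run a breadth-first search in $H_i$, keeping a link from $v$ to each position reached. One \emph{scan} takes a visited position $u$ and an end $x$ of a link of $E$ with $|u-x|\le U_i$, and produces the corresponding neighbour of $u$. Some cells are \emph{owned}, as described in case~4 below. No cell is owned at the start of a phase.

The first three of the following tests are applied, in order, to each newly reached position $u$, including $v$ itself. A position that passes them becomes visited. The search stops as soon as one of the five cases applies.

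\begin{enumerate}
\item \emph{The position $u$ is in $N(\rho+\Lambda)$.} We have a link $(v,t)$ of radius $\rho-5\Lambda$ with $t=u\in N(\rho+\Lambda)$. For each seed $s$ of $v$, composition gives the link $(s+d_s,t)$. We answer the cell $C$ of $s$ with the shift $\tau_C=t-s-d_s$. Every $x\in C$ satisfies $|x-s-d_s|\le\Lambda$. Hence $(x,x+\tau_C)$ is a link of radius $\rho-6\Lambda=18\Lambda$, and $x+\tau_C\in N(\rho+2\Lambda)\subseteq N(2\rho)$.

\item \emph{The cell of $u$ contains another position $u'$ visited by this search.} Composing through $v$ gives the link $(u,u')$ of radius $\rho-5\Lambda$, with $0<|u-u'|<L$. Lemma~\ref{lem:links}(3) gives a link $(u,t)$ of the same radius with $t\in N(\rho)$. We compose it with $(v,u)$ and answer as in case~1.

\item \emph{The cell of $u$ is owned by another centre $v'$.} Let $u'$ be the position of this cell visited by $v'$, and let $e=u'-u$, so that $|e|<L$. For each seed $s$ of $v$, shift the path from $s+d_s$ through $v$ to $u$ by $e$. The result is a path in $H_{i+1}$ from $s+d_s+e$ to $u'$, and $u'$ is connected to $v'$. We attach $s$ to $v'$ with offset $d_s+e$. Shifting and composing the stored links gives the required link of radius $\rho-U_{i+1}$. The position $v$ ceases to be a centre.

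\item \emph{The search has made $2^i$ scans.} The centre $v$ \emph{wins}. It keeps its seeds for the next phase, and for the rest of this phase it owns the cells of the positions it visited.

\item \emph{Nothing is left to scan.} The visited positions form a component $K$ of $H_i$, which avoids $N(\rho+\Lambda)$. We declare the cells of all seeds of $v$ free.
\end{enumerate}

To justify case~5, let $x$ be in the cell of a seed $s$ of $v$, and let $e=x-s-d_s$. Then $|e|\le(i+1)L$, and $x\in K+e$ because $s+d_s\in K$. An edge of $(E,4\Lambda)$ at a position of $K+e$, shifted by $-e$, is an edge of $H_i$ at a position of $K$. So $K+e$ is closed under the edges of $(E,4\Lambda)$. Since $|e|\le\Lambda$, the set $K+e$ avoids $N(\rho)$. Hence $x$ is not connected to $N(\rho)$, as required.

\paragraph{Termination and time.} By tests~2 and~3, the positions visited by the winners of a phase lie in pairwise distinct cells. An end of a link is within distance $5\Lambda$ of at most $10\lambda+2$ cells. So the winners of a phase together make at most
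\[
X=2|E|(10\lambda+2)=\bigO(k\lambda^2)
\]
scans, and phase $i$ has at most $X/2^i$ winners. By the choice of $\lambda$ we have $2^{\lambda-2}>X$, so the last phase has no winner. Case~3 cannot occur in that phase either, and therefore every seed is answered.

Phase $0$ has $\bigO(k\lambda)$ centres. For $i\ge1$, the centres of phase $i$ are the winners of phase $i-1$, and each makes at most $2^i$ scans. So each phase makes $\bigO(k\lambda^2)$ scans and updates $\bigO(k\lambda)$ seeds. We keep $\Gamma$ and the ends of the links in sorted arrays, and the visited and owned cells in balanced search trees. A scan then takes $\bigO(\lambda)$ time, and the $\lambda-1$ phases take $\bigO(k\lambda^4)$ time in total. \qed

\subsection{Proof of Lemma \ref{lem:sparse}}

Form the multigraph whose vertices are the $M$ cells, with one edge for each link of $F$, joining the cells of its two ends. Loops are allowed. We repeat the following until no vertex remains.

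Pick a vertex $C_0$, and let $B_h$ be the ball of radius $h$ around it in the remaining graph. Take the smallest $h\ge0$ with $|B_{h+1}|\le2|B_h|$. Then $2^h\le|B_h|\le M$, so $h\le\lambda-2$. We will output at most $|B_{h+1}|$ links that replace all edges incident to $B_h$, and then delete $B_h$ together with these edges. Each vertex is deleted once, so at most $2M$ links are output overall.

\paragraph{Tree links.} Take a breadth-first tree of $B_{h+1}$, and let $o$ be the first position of $C_0$. We choose a position $o_C$ for each $C\in B_{h+1}$, starting with $o_{C_0}=o$. If $C'$ is a child of $C$ through the link $(x,y)$, with $x\in C$ and $y\in C'$, we put
\[
o_{C'}=o_C+y-x .
\]
By induction, if $C$ has depth $j$, then $o_C$ is at distance less than $(j+1)L\le\Lambda$ from every position of $C$. So $(o_C,o_{C'})$ is the link $(x,y)$ shifted by less than $\Lambda$. Composing along the tree gives links $(o,o_C)$ of radius $17\Lambda$. We output them for all $C\ne C_0$.

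\paragraph{One periodic link.} Consider an edge $(x,y)$ incident to $B_h$, with $x\in C$ and $y\in C'$. Both cells are in $B_{h+1}$. Let
\[
\alpha=x-o_C,\qquad \alpha'=y-o_{C'},\qquad p=\alpha'-\alpha ,
\]
so that $|\alpha|,|\alpha'|<\Lambda$ and $|p|<2\Lambda$. Compose the link $(o,o_C)$, the link $(x,y)$ shifted by $-\alpha$, and the link $(o_{C'},o)$ shifted by $p$. The result is the link $(o,o+p)$, of radius $15\Lambda$. If some edge gives $p\neq0$, let $g<2\Lambda$ be the greatest common divisor of all nonzero values $p$. By Lemma~\ref{lem:links}(4), $(o,o+g)$ is a link of radius $13\Lambda$, and we output it.

\paragraph{Correctness and time.} All output links have radius at least $12\Lambda$, and their ends are within distance $2\Lambda$ of the given cells. Take an edge $(x,y)$ as above and $|d|\le L$. In $(E',2\Lambda)$, the tree links connect $x+d$ to $o+\alpha+d$, and $y+d$ to $o+\alpha'+d$. These two positions are within distance $2\Lambda$ of $o$, and they are either equal or differ by a multiple of $g$. In the second case the link $(o,o+g)$ connects them in steps of length $g$. So the two ends of every edge of $(F,L)$ are connected in $(E',2\Lambda)$.

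Building the multigraph by sorting takes $\bigO(k\lambda^3)$ time. Growing a ball examines only edges incident to $B_h$, and these are then deleted. Each of the at most $M$ balls spends $\bigO(\log n)$ further steps on Euclid's algorithm. The total is $\bigO(k\lambda^3+k\lambda\log n)$. \qed

\end{document}
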